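\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Steady water waves with strong surface tension]{Steady water waves with strong surface tension: speed bounds and classification results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with steady irrotational capillary-gravity waves on water of finite depth, without any assumption of smallness, periodicity, or symmetry. We first show that the Froude number of a solitary wave is less than $\sqrt2$, whatever the surface tension. Writing the dynamic boundary condition as a nonlocal equation of order zero, we then determine all steady waves whose total head $R$ satisfies $3gR^2\leq\sigma$. Apart from the uniform streams, they form a single family of symmetric periodic waves, parametrized by the flow force, which ends in one solitary wave of depression. In particular, for Bond number at least $12$, solitary waves are subcritical, symmetric, monotone, and uniquely determined by their speed.
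\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

We study two-dimensional waves of permanent form on an irrotational layer of water over a flat bed, under the action of gravity $g$ and surface tension $\sigma$. Many such waves have been constructed. The question addressed here is the converse one: which waves can occur at all? In particular, we ask whether a solitary wave has to be symmetric, whether it is determined by its speed, and which speeds are possible.

For pure gravity waves much is known. Solitary waves have Froude number $F>1$ \cite{KLW}, they are symmetric and monotone \cite{CS}, and they satisfy $F<\sqrt2$ \cite{KP,St}. Benjamin and Lighthill \cite{BL} proposed to describe all steady waves by their flux, total head, and flow force, the latter lying between the values for the two uniform streams. These bounds were verified for periodic waves in \cite{Be}, and the full picture was obtained for near-critical heads in \cite{KK}.

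The maximum principle arguments behind these results break down when the boundary condition contains the curvature. For weak surface tension the conclusions fail too: there are secondary bifurcations of periodic waves \cite{TJ}, and infinitely many multi-troughed solitary waves occur for certain Bond numbers $B$ close to $1/3$ \cite{BGT}. For $B>1/3$, Amick and Kirchg\"assner \cite{AK} reduced the problem for small near-critical waves to a planar differential equation and found a solitary wave of depression. Larger waves were computed in \cite{HV}. Global continua of periodic waves are known \cite{WW}, but it is not known which waves they contain, and their shape is hard to control even in model equations \cite{EJMR}. Concerning speeds, Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} proved that there are no solitary waves when $g=0$, and they single out the determination of the possible speeds as a further problem. To our knowledge, when both $g$ and $\sigma$ are positive, neither symmetry, nor uniqueness, nor an upper bound on the speed has been established for solitary waves of arbitrary amplitude.

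Our first main result, Theorem \ref{T:1}, states that $F<\sqrt2$ for every solitary wave and every $\sigma>0$. Our second main result, Theorem \ref{T:2}, lists all steady waves whose total head is at most $1/\sqrt3$ times the capillary length $\sqrt{\sigma/g}$. In this range the description proposed by Benjamin and Lighthill holds exactly, uniqueness included. There are no asymmetric, multimodal, quasiperiodic, or overhanging waves, although troughs may come arbitrarily close to the bed. Together, the two theorems answer the above questions on solitary waves for $B\geq12$, cf. Corollary \ref{C:1}. These thresholds are explicit but not claimed to be optimal, and the classification for smaller surface tension is left open.

One step in the proof of Theorem \ref{T:2} resembles an idea of Martin and Matioc \cite{MM}, see also \cite{MM2}. They invert the operator $1-\p_q^2$ on the free surface, and so turn the second-order capillary boundary condition into a nonlocal equation of order zero, to which they apply local bifurcation theory. We invert the second derivative with Cauchy data instead of periodic conditions. The resulting equation of order zero is a contraction in a weighted space, on a set which is shown to contain every steady wave. Exponential weights and truncations are borrowed from center manifold theory \cite{AT,FS,Mi}, where they are used near an equilibrium. The a priori bounds which make the reduction global include a logarithmic estimate in the spirit of \cite{BM}. Theorem \ref{T:1} rests on the conservation of the flow force, as does \cite{KLW}, and on Steffensen's form of Jensen's inequality \cite{Ste}, applied along a curve on which the velocity is horizontal.

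The paper is organized as follows. In Section \ref{Sec:2} we formulate the problem, prove the speed bound, and state the classification. The latter is proved in Section \ref{Sec:3}.

\section{The conformal formulation of the steady water wave problem and the main results}\label{Sec:2}

We work in the frame moving with the wave, take the density to be one, and place the bed at height zero. Let $m>0$ be the flux and $R>0$ the total head, so that on the free surface
\[
\tfrac12(\text{speed})^2+g\cdot\text{height}-\sigma\cdot\text{curvature}=gR .
\]
Lengths are measured in units of $R$. The problem then depends only on
\[
\beta:=\frac{\sigma}{gR^2}\qquad\text{and}\qquad\lambda:=\frac{m^2}{2gR^3}.
\]
Let $\zeta=\phi+i\psi$ be the complex potential divided by $m$. It ranges over the strip $\Sigma:=\{0<\psi<1\}$. The position $z=x+iy$ is a holomorphic function of $\zeta$, real for $\psi=0$, and following Levi-Civita we write
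\[
z'=e^{-\omega},\qquad \omega(\phi+i\psi)=\tau^\psi(\phi)-i\theta^\psi(\phi).
\]
Thus $e^{\tau^\psi}$ is proportional to the speed and $\theta^\psi$ is the angle of the flow. On the surface we set $\tau:=\tau^1$, $\theta:=\theta^1$, and $k:=\theta'$, so that the curvature is $e^\tau k$. We also put
\begin{equation}\label{means}
\Theta:=\int_0^1\tau^\psi\,d\psi,\qquad h:=\int_0^1e^{-\tau^\psi}\cos\theta^\psi\,d\psi,\qquad X:=\int_0^1e^{\tau^\psi}\cos\theta^\psi\,d\psi .
\end{equation}
The function $h=y(\cdot+i)$ is the height of the surface.

\begin{defn}\label{D:1}
A \emph{steady wave} is a bounded continuous function $\omega$ on $\ov\Sigma$, holomorphic in $\Sigma$ and real for $\psi=0$, such that $h>0$, $\theta\in C^1(\R)$, and
\begin{equation}\label{B}
\beta k=\lambda e^{\tau}-(1-h)e^{-\tau}\qquad\text{on $\R$.}
\end{equation}
It is a \emph{stream} if $\omega$ is constant. It is a \emph{solitary wave} of depth $d>0$ if $\omega$ is not constant and $\omega\to-\log d$ as $|\phi|\to\infty$, uniformly in $\psi$.
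\end{defn}

The surface may overhang or even intersect itself, and no rate of decay is imposed on solitary waves. By \eqref{B}, the function $k$ is bounded.

If $w$ is continuous on $\ov\Sigma$, holomorphic in $\Sigma$, and real for $\psi=0$, then $\int_0^1\re w\,d\psi$ is the imaginary part at $\phi+i$ of a primitive of $w$ which is real for $\psi=0$. Its derivative is therefore $\im w(\phi+i)$. Taking $w=\omega$ and $w=e^{\mp\omega}$, we get
\begin{equation}\label{der}
\Theta'=-\theta,\qquad h'=e^{-\tau}\sin\theta,\qquad X'=-e^\tau\sin\theta .
\end{equation}
From \eqref{B} and \eqref{der} it follows that the \emph{flow force}
\begin{equation}\label{S}
S:=\lambda X+h-\frac{h^2}2+\beta(1-\cos\theta)
\end{equation}
is independent of $\phi$.

The streams are given by $\omega=-\log d$ with $d^2(1-d)=\lambda$. Their flow force is $S_0(d)$, where
\[
S_0(h):=\frac\lambda h+h-\frac{h^2}{2}.
\]
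There is no stream for $\lambda>4/27$. For $\lambda\leq4/27$ the depths are $d_-\leq2/3\leq d_+$, and we set $S_\pm:=S_0(d_\pm)$. If $\lambda<4/27$, then $d_-<2/3<d_+$ and $S_-<S_+$.

For a solitary wave, \eqref{B} shows that $k$ has a limit at infinity, which vanishes because $\theta$ is bounded. Hence $d^2(1-d)=\lambda$ and $S=S_0(d)$. In terms of the physical depth $dR$ and the wave speed $c=m/(dR)$, its Froude and Bond numbers are given by
\begin{equation}\label{FB}
F^2:=\frac{c^2}{gdR}=\frac{2(1-d)}{d},\qquad B:=\frac{\sigma}{g(dR)^2}=\frac{\beta}{d^2}.
\end{equation}

\begin{thm}[Speed bound]\label{T:1}
Let $\beta>0$ be arbitrary. Every solitary wave satisfies $F<\sqrt2$. Moreover, there is a point on its surface at which $\theta=0$ and $h>F^2d$.
\end{thm}

\begin{rem}
The nonexistence result of \cite{IPTT} for $g=0$ thus persists as long as $2g\cdot\text{depth}\leq c^2$. Irrotationality matters here, since pure capillary solitary waves exist on flows with constant vorticity \cite{HLTZ}.
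\end{rem}

\begin{proof}[Proof of Theorem \ref{T:1}]
We first show that $h<1$. This is clear if $h\leq d$ everywhere. Otherwise $h$ attains its maximum at some $\phi$, and the bounded harmonic function $y$ is maximal at $\phi+i$. At this point $\sin\theta=0$ and $e^{-\tau}\cos\theta=\p_\psi y\geq0$, so $\cos\theta=1$. We also have $k\leq0$ there, since otherwise $h$ would increase to the right of $\phi$. Now \eqref{B} gives $h<1$.

Next we extend $\omega$ by reflection to the strip $|\psi|<1$. As $\omega$ is not constant, neither is $\tau^0$. Therefore $\tau^0$ attains a global maximum $t_0>-\log d$ or a global minimum $t_0<-\log d$ at some $\zeta_0\in\R$. Consider the first case. Near any point, $\omega$ minus its value there is a power of a local coordinate. Hence there is a piecewise analytic path $\zeta(t)$, $t_0\leq t<t_1$, with
\[
\zeta(t_0)=\zeta_0\qquad\text{and}\qquad\omega(\zeta(t))=t,
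\]
and we take one which cannot be continued. Then $t_1<\infty$ because $\omega$ is bounded. The path leaves every compact subset of the strip as $t\to t_1$: otherwise it would converge to a point of the discrete set $\omega^{-1}(t_1)$ and could be continued.

By the choice of $t_0$, the path does not return to the real axis, so after a reflection we may assume that $\psi(t):=\im\zeta(t)\in(0,1)$ for $t\neq t_0$. It is bounded, since $\omega\to-\log d<t_0$ at infinity. Thus it accumulates at a point $\phi_1+i$ with $\tau(\phi_1)=t_1$ and $\theta(\phi_1)=0$. In the second case we obtain in the same way a path on which $t$ decreases from $t_0$ to some $t_1<t_0$. The computations below hold in both cases.

Along the path we have $\im(e^{\mp\omega}d\zeta)=e^{\mp t}d\psi$. Integrating by parts and passing to the limit, we find that at $\phi_1$
\[
h=e^{-t_1}+\int_{t_0}^{t_1}e^{-t}\psi(t)\,dt,\qquad X=e^{t_1}-\int_{t_0}^{t_1}e^{t}\psi(t)\,dt .
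\]
The first relation shows that $b:=-\log h$ lies strictly between $t_0$ and $t_1$. Consequently,
\begin{align*}
hX-1&=e^{-b}X+e^bh-2=2\cosh(t_1-b)-2-2\int_{t_0}^{t_1}\sinh(t-b)\psi(t)\,dt\\
&=2\int_b^{t_1}\sinh(t-b)(1-\psi(t))\,dt+2\int_{t_0}^b\sinh(b-t)\psi(t)\,dt>0 .
\end{align*}
Evaluating \eqref{S} at $\phi_1$, we get $S_0(d)=S>S_0(h)$. Since $\lambda=d^2(1-d)$, this reads
\[
0>S_0(h)-S_0(d)=(h-d)^2\Big(\frac{1-d}{h}-\frac12\Big).
\]
Hence $F^2d=2(1-d)<h<1$. It follows that $d>1/2$, that is, $F^2<2$.
\end{proof}

We turn to the classification. Waves which differ by a horizontal translation are identified.

\begin{thm}[Classification]\label{T:2}
Let $\beta\geq3$. If $\lambda>4/27$, there is no steady wave. If $\lambda=4/27$, the only steady wave is the stream of depth $2/3$. If $\lambda<4/27$, every steady wave satisfies $S_-\leq S\leq S_+$, and the following hold.
\begin{itemize}
\item[$(i)$] The only wave with $S=S_-$ is the stream of depth $d_-$.
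\item[$(ii)$] For each $S\in(S_-,S_+)$ there is exactly one wave. It is periodic, has one crest and one trough per minimal period, is symmetric about both, and is strictly monotone between them.
\item[$(iii)$] The waves with $S=S_+$ are the stream of depth $d_+$ and exactly one solitary wave. The latter has depth $d_+$, is symmetric about its only trough, and is strictly monotone on either side of it.
\end{itemize}
In all cases the map $z$ is injective and the surface is a graph.
\end{thm}

\begin{cor}[Solitary waves]\label{C:1}
Let $B\geq12$ and $F>0$. If $F\geq1$, there is no solitary wave with these Bond and Froude numbers. If $F<1$, there is exactly one. It is a symmetric and monotone wave of depression, and $F^2<\min h/d<1.11F$.
\end{cor}

\begin{rem}
For $F\leq1$ the proof of Corollary \ref{C:1} only requires $B\geq27/4$. Some lower bound on $\beta$ is necessary in Theorem \ref{T:2}. Indeed, the multi-troughed waves of \cite{BGT} occur for $(B,F)$ arbitrarily close to $(1/3,1)$, that is, for $\beta$ close to $4/27$. The optimal threshold therefore lies between $4/27$ and $3$.
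\end{rem}

\section{A nonlocal equation of order zero for the curvature}\label{Sec:3}

In this section we prove Theorem \ref{T:2} and Corollary \ref{C:1}. We assume throughout that $\beta\geq3$.

For $0<\psi<1$, let $P_\psi$ be the convolution with the Poisson kernel of the strip,
\[
\frac{\sin\pi\psi}{2(\cosh\pi\phi+\cos\pi\psi)},
\]
and let $P_0:=0$ and $P_1:={\rm id}$. These operators preserve positivity, and
\begin{equation}\label{P}
P_\psi1=\psi,\qquad P_\psi\cosh(\pi\,\cdot/2)=\sin(\pi\psi/2)\cosh(\pi\,\cdot/2).
\end{equation}
For a steady wave we have $\theta^\psi=P_\psi\theta$ and, by the Cauchy--Riemann equations, $\p_\psi\tau^\psi=\p_\phi\theta^\psi=P_\psi k$. Therefore
\begin{equation}\label{rep}
\theta^\psi=P_\psi\theta,\qquad \tau^\psi=\Theta+K_\psi k,\qquad\text{where}\quad K_\psi k:=\int_0^1\big(s-{\bf 1}_{\{s>\psi\}}\big)P_sk\,ds .
\end{equation}

We proceed in three steps. First we confine $(\Theta,\theta,k)$ to an explicit box, cf. Lemmas \ref{L:1} and \ref{L:2}. Next we show that in this box a wave is determined by the values of $\Theta$ and $\theta$ at a single point, cf. Proposition \ref{P:1}. Finally, we find the phase portrait of the resulting planar system with the help of the flow force, cf. Lemmas \ref{L:5} and \ref{L:6}.

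\begin{lemma}\label{L:1}
Every steady wave satisfies $h<1$ and $|\theta|<0.586$.
\end{lemma}
\begin{proof}
By \eqref{B}, we have $h<1$ at every point where $k\leq0$. Moreover, the function $E:=(1-h)^2/2-\beta(1-\cos\theta)$ satisfies $E'=-\lambda e^\tau\sin\theta$.

Assume that $\theta(\phi_0)>0$, and let $[\phi_0,\phi_1)$ be the maximal interval on which $\theta>0$. Then $\theta\to0$ as $\phi\to\phi_1$. This is also true if $\phi_1=\infty$, since in that case $\theta=-\Theta'$ is integrable on $[\phi_0,\infty)$ and Lipschitz continuous. In particular, $k\leq0$ along a sequence tending to $\phi_1$.

Consider a subinterval $(\phi_2,\phi_1)$ on which $\theta<\pi$. There $h$ increases, so $h<1$, while $E$ decreases to a nonnegative limit. Hence
\[
1-\cos\theta\leq\frac{(1-h)^2}{2\beta}\leq\frac16\qquad\text{on $(\phi_2,\phi_1)$,}
\]
that is, $\theta\leq\arccos(5/6)<0.586$. By continuity we may take $\phi_2=\phi_0$, and the claim holds at $\phi_0$.

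Points with $\theta<0$ are treated by applying this to the reflected wave $\ov{\omega(-\ov\zeta)}$. Finally, if $\theta(\phi_0)=0$, then either $k(\phi_0)\leq0$, or $h$ increases immediately to the right of $\phi_0$, where $\theta>0$. In both cases $h(\phi_0)<1$.
\end{proof}

The next lemma excludes small regions of large curvature. The bounds do not depend on $\lambda$.

\begin{lemma}\label{L:2}
Every steady wave satisfies
\[
e^{-\Theta}\leq1.076,\qquad\lambda e^\Theta\leq0.764,\qquad-0.1\leq k\leq0.292 .
\]
\end{lemma}
\begin{proof}
We have $|\theta^\psi|\leq0.59\psi$, and $-\log\cos t\leq0.6t^2$ for $|t|\leq0.59$. Jensen's inequality applied to \eqref{means} thus gives
\begin{equation}\label{J}
h\geq0.93\,e^{-\Theta},\qquad X\geq0.93\,e^{\Theta}.
\end{equation}
The first bound of the lemma follows from $h<1$.

Let $r:=\tau-\Theta=\int_0^1sP_sk\,ds$. We claim that, for either choice of sign and for $0<C\leq0.26$,
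\begin{equation}\label{cl}
\pm k\leq Ce^{\pm r}\ \text{ on $\R$}\qquad\text{implies}\qquad M:=\sup(\pm k)\leq Ce^{0.43C}.
\end{equation}
Note that $0\leq M<\infty$, and that $\pm r\leq M/3$ by \eqref{P}. The odd extension of $\theta^\psi(\phi)$ is harmonic for $|\psi|<1$, so the interior gradient estimate yields
\[
|P_sk|=|\p_\phi\theta^s|\leq\frac4\pi\cdot\frac{0.586}{1-s}\leq\frac{3}{4(1-s)} .
\]
If $M\geq3/4$, we deduce that
\[
\pm r\leq\int_0^1\min\Big\{M,\frac3{4(1-s)}\Big\}\,ds=\frac34+\frac34\log\frac{4M}3 .
\]
This leads to $M\leq Ce^{3/4}\cdot4M/3<M$, which is absurd. Hence $M<3/4$. Using $M\leq Ce^{M/3}$ twice, we obtain first $M\leq Ce^{1/4}$ and then \eqref{cl}.

By \eqref{B} and \eqref{J},
\[
-k\leq\frac{(1-h)h}{0.93\,\beta}\,e^{-r}\leq0.09\,e^{-r},
\]
and \eqref{cl} gives $k\geq-0.1$. It follows that $r\geq-1/30$ and $\tau^\psi\leq\tau+1/20$.

We now bound the flow force. Let $\phi_n$ minimize $\Theta(\phi)+\phi^2/n$. Then $\theta(\phi_n)\to0$ and $k(\phi_n)\leq2/n$. At these points, \eqref{B} and \eqref{J} show that
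\[
\lambda X\leq e^{1/20}\lambda e^\tau\leq e^{1/20}(1-h)e^{-\Theta-r}+o(1)\leq1.17\,h(1-h)+o(1).
\]
Therefore $S\leq\max_h(2.17h-1.67h^2)<0.71$. Since $\lambda X\leq S$ everywhere, \eqref{J} yields $\lambda e^\Theta\leq0.764$. Finally, $k\leq\lambda e^{\Theta+r}/\beta\leq0.26\,e^r$, and \eqref{cl} gives $k\leq0.292$.
\end{proof}

By these two lemmas, for every steady wave the triple $(\Theta,\theta,k)$ takes values in a compact subset of the interior of
\[
Q:=I\times[-0.59,0.59]\times[-0.3,0.3],\qquad I:=\{A\in\R:\ e^{-A}\leq1.08,\ \lambda e^A\leq0.77\}.
\]
If $I$ is empty there is no wave, so $\lambda>4/27$ and there is nothing to prove. We assume from now on that $I$ is not empty.

Given any continuous map $(\Theta,\theta,k):\R\to Q$, whose components need not be related, we define $\tau^\psi$ and $\theta^\psi$ by \eqref{rep}, then $h$ by \eqref{means}, and we set
\[
\cF(\Theta,\theta,k):=\lambda e^{\tau^1}-(1-h)e^{-\tau^1}.
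\]
The operator $\cF$ is nonlocal, but involves no derivatives of its arguments.

\begin{lemma}\label{L:3}
The steady waves correspond one-to-one to the functions $\Theta\in C^2(\R)$ for which, with $\theta=-\Theta'$ and $k=\theta'$, the triple $(\Theta,\theta,k)$ takes values in $Q$ and solves $\beta k=\cF(\Theta,\theta,k)$.
\end{lemma}
\begin{proof}
We have seen that a wave yields such a function, and it is recovered from it by \eqref{rep}. Conversely, given $\Theta$, define $\tau^\psi$ and $\theta^\psi$ by \eqref{rep}. They are bounded and continuous on $\ov\Sigma$, and $\theta^\psi$ is harmonic. Choose $\tilde\tau^\psi$ so that $\tilde\tau^\psi-i\theta^\psi$ is holomorphic in $\Sigma$. As $\p_\psi\tilde\tau^\psi=P_\psi k=\p_\psi\tau^\psi$, the difference $\tilde\tau^\psi-\tau^\psi$ is a continuous function of $\phi$ alone. By the argument leading to \eqref{der}, the mean of $\tilde\tau^\psi$ in $\psi$ has derivative $-\theta$. The mean of $\tau^\psi$ is $\Theta$, which has the same derivative. So the difference is constant and $\omega:=\tau^\psi-i\theta^\psi$ is holomorphic. Since $\cos\theta^\psi>0$, we have $h>0$, and \eqref{B} holds by assumption.
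\end{proof}

We measure continuous functions on $\R$ in the norm
\[
\|u\|:=\sup_{\phi\in\R}\frac{|u(\phi)|}{\cosh(\pi\phi/2)} .
\]
For a nonnegative weight $\rho$, the integral $\int_0^1|s-{\bf 1}_{\{s>\psi\}}|\rho(s)\,ds$ is largest at $\psi=0$ or $\psi=1$, because its derivative is $(2\psi-1)\rho(\psi)$. Taking $\rho(s)=s$ and $\rho(s)=\sin(\pi s/2)$, we infer from \eqref{P} that
\begin{equation}\label{K}
\sup|K_\psi u|\leq\frac13\sup|u|,\qquad\|K_\psi u\|\leq\frac4{\pi^2}\|u\|,\qquad\|K_1u-K_\psi u\|\leq\frac2\pi\|u\| .
\end{equation}
In particular, for every triple with values in $Q$,
\begin{equation}\label{box}
|\tau^\psi-\Theta|\leq0.1,\qquad\lambda e^{\tau^\psi}\leq0.86,\qquad e^{-\tau^\psi}\leq1.2,\qquad0<h\leq1.2 .
\end{equation}
Below, $\delta$ denotes the difference of corresponding quantities.

\begin{lemma}\label{L:4}
Any two continuous triples with values in $Q$ satisfy
\[
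\|\delta\cF\|\leq2.06\,\|\delta\Theta\|+0.35\,\|\delta\theta\|+0.84\,\|\delta k\| .
\]
\end{lemma}
\begin{proof}
As $Q$ is convex, we may differentiate along the segment joining the two triples. The derivative of $\cF$ is
\begin{equation}\label{lin}
a\,\delta\tau^1-e^{-\tau^1}\int_0^1e^{-\tau^\psi}\big(\cos\theta^\psi\,\delta\tau^\psi+\sin\theta^\psi\,\delta\theta^\psi\big)\,d\psi,
\end{equation}
where $a:=\lambda e^{\tau^1}+(1-h)e^{-\tau^1}$. Distinguishing the two signs of $a$ and using \eqref{box}, we get
\[
|a|+he^{-\tau^1}\leq\max\big\{\lambda e^{\tau^1}+e^{-\tau^1},\,(2h-1)e^{-\tau^1}\big\}\leq2.06 .
\]
We also have $e^{-\tau^1-\tau^\psi}|\sin\theta^\psi|\leq1.44\cdot0.59\,\psi\leq0.85\,\psi$. By \eqref{P} and \eqref{K}, the norm of \eqref{lin} is therefore at most
\[
2.06\Big(\|\delta\Theta\|+\frac4{\pi^2}\|\delta k\|\Big)+0.85\,\|\delta\theta\|\int_0^1\psi\sin\frac{\pi\psi}2\,d\psi .
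\]
The last integral equals $4/\pi^2$, and the claim follows.
\end{proof}

Let $\Pi:\R^3\to Q$ be the nearest point projection, which acts on each coordinate separately. We consider the truncated problem
\begin{equation}\label{T}
\Theta'=-\theta,\qquad\theta'=k,\qquad\beta k=\cF\big(\Pi(\Theta,\theta,k)\big),
\end{equation}
for $\Theta\in C^2(\R)$. Its right-hand side is bounded, and it satisfies the estimate of Lemma \ref{L:4} for all continuous triples. The problem is invariant under translations and under the reflection $\Theta\mapsto\Theta(-\,\cdot)$. By Lemma \ref{L:3}, the steady waves are exactly its solutions with values in $Q$.

\begin{prop}\label{P:1}
For every $(A,A')\in\R^2$, problem \eqref{T} has a unique solution with $\Theta(0)=A$ and $\theta(0)=A'$. Any two solutions satisfy
\begin{equation}\label{stab}
\|\delta k\|\leq1.9\,|\delta A|+1.2\,|\delta A'| .
\end{equation}
\end{prop}
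\begin{proof}
We invert the second derivative by setting
\[
\theta(\phi)=A'+\int_0^\phi k(s)\,ds,\qquad\Theta(\phi)=A-A'\phi-\int_0^\phi(\phi-s)k(s)\,ds .
\]
Then \eqref{T} becomes a fixed point equation of order zero for $k$ in the Banach space of continuous functions with $\|k\|<\infty$. Every solution belongs to this space, as its $k$ is bounded. Since $|\phi|\leq0.43\cosh(\pi\phi/2)$, we have
\begin{equation}\label{V}
\|\delta\theta\|\leq|\delta A'|+\frac2\pi\|\delta k\|,\qquad\|\delta\Theta\|\leq|\delta A|+0.43\,|\delta A'|+\frac4{\pi^2}\|\delta k\| .
\end{equation}
Lemma \ref{L:4} now gives
\begin{equation}\label{con}
\|\delta(\cF\circ\Pi)\|\leq1.9\,\|\delta k\|+2.06\,|\delta A|+1.24\,|\delta A'| .
\end{equation}
As $\beta\geq3$, the contraction principle applies, and \eqref{stab} follows from \eqref{con}.
\end{proof}

Let $G(A,A')$ be the value $k(0)$ for the solution in Proposition \ref{P:1}. The function $G$ is Lipschitz continuous, and it is even in $A'$. By translation invariance, the solutions of \eqref{T} are precisely those of the planar system
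\begin{equation}\label{ODE}
\Theta'=-\theta,\qquad\theta'=G(\Theta,\theta).
\end{equation}
In particular, $\Theta$ is even about every zero of $\theta$.

For $A\in I$ we write $(\Theta_A,\theta_A,k_A)$ for the solution with data $(A,0)$, and we introduce
\[
f(A):=\lambda e^A-(1-e^{-A})e^{-A}.
\]
If $\lambda>4/27$, then $f>0$. If $\lambda\leq4/27$, the zeros of $f$ are $A_\pm:=-\log d_\pm$. They satisfy $A_+\leq A_-$ and, by Lemma \ref{L:2}, they lie in the interior of $I$. The function $f$ is negative on $(A_+,A_-)$ and positive outside $[A_+,A_-]$.

\begin{lemma}\label{L:5}
Let $A\in I$. Then $\|k_A\|\leq1.8\,|k_A(0)|$, and $k_A(0)$ has the same sign as $f(A)$. In particular, one of them vanishes only if the other does.
\end{lemma}
\begin{proof}
We compare the solution with its translate by $\e$. Here $\delta A=o(\e)$ and $\delta A'=\e k_A(0)+o(\e)$. By \eqref{stab} and \eqref{V},
\[
\|\theta_A(\cdot+\e)-\theta_A\|\leq\Big(1+\frac2\pi\cdot1.2\Big)|\e k_A(0)|+o(\e).
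\]
Dividing by $|\e|$ and letting $\e\to0$, we obtain the first claim. Next, the value of $\cF(\Pi(\Theta_A,0,0))$ at $\phi=0$ is $f(A)$. Lemma \ref{L:4} and the bound $\|\theta_A\|\leq(2/\pi)\|k_A\|$ give
\[
|\beta k_A(0)-f(A)|\leq\Big(0.35\cdot\frac2\pi+0.84\Big)\|k_A\|\leq2\,|k_A(0)| .
\]
Since $\beta\geq3$, this proves the second claim.
\end{proof}

For $A\in I$, let $\tau_A^\psi$ and $h_A$ be the values at $\phi=0$ of the functions $\tau^\psi$ and $h$ associated with $\Pi(\Theta_A,\theta_A,k_A)$. As $\theta_A$ is odd, all $\theta^\psi$ vanish at $\phi=0$, so that $h_A=\int_0^1e^{-\tau_A^\psi}d\psi$. We define
\[
\mathcal S(A):=\lambda\int_0^1e^{\tau_A^\psi}\,d\psi+h_A-\frac{h_A^2}2 .
\]
Whenever $\Theta_A$ corresponds to a steady wave, $\mathcal S(A)$ is its flow force. In particular, $\mathcal S(A_\pm)=S_\pm$.

\begin{lemma}\label{L:6}
The function $\mathcal S$ is Lipschitz continuous on $I$. It is strictly increasing on intervals where $f>0$, and strictly decreasing on intervals where $f<0$.
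\end{lemma}
\begin{proof}
By \eqref{K} and \eqref{stab}, we have
\[
|\tau_{A+\e}^\psi-\tau_A^\psi-\e|\leq\frac4{\pi^2}\cdot1.9\,|\e|\leq0.8\,|\e| .
\]
Hence $\mathcal S$ is Lipschitz continuous, and
\[
\frac{\mathcal S(A+\e)-\mathcal S(A)}\e=\int_0^1\mathcal E(\psi)\,\frac{\tau_{A+\e}^\psi-\tau_A^\psi}{\e}\,d\psi+O(\e),
\]
where the quotient under the integral lies in $[0.2,1.8]$ and
\[
\mathcal E(\psi):=\lambda e^{\tau_A^\psi}-(1-h_A)e^{-\tau_A^\psi}.
\]
By \eqref{T}, we have $\mathcal E(1)=\beta k_A(0)$. Moreover, \eqref{K}, \eqref{box}, and Lemma \ref{L:5} show that
\[
|\mathcal E(\psi)-\mathcal E(1)|\leq2.06\,|\tau_A^\psi-\tau_A^1|\leq2.06\cdot\frac2\pi\cdot1.8\,|k_A(0)|\leq2.4\,|k_A(0)| .
\]
If $f(A)\neq0$, then $\mathcal E$ therefore has the sign of $f(A)$ on all of $[0,1]$. The same is true of $\mathcal S'(A)$ wherever this derivative exists, and the claim follows.
\end{proof}

We can now assemble the phase portrait.

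\begin{proof}[Proof of Theorem \ref{T:2}]
By Lemma \ref{L:1}, every wave satisfies $\re z'>0$ on the convex set $\ov\Sigma$. Thus $z$ is injective and the surface is a graph.

\emph{Uniqueness.} Consider a steady wave which is not a stream. It is a bounded nonconstant orbit of \eqref{ODE}, so all zeros of $\theta$ are simple. By \eqref{der}, they are the crests, where $k<0$ and $\Theta$ has a local minimum, and the troughs, where $k>0$ and $\Theta$ has a local maximum. The wave is symmetric about each of them and strictly monotone in between.

Suppose that $\theta$ has no zero on a half-line. Then $\Theta$ is monotone there and tends to some $A\in I$, while $\theta\to0$. The point $(A,0)$ is an equilibrium of \eqref{ODE}, so $k\to0$. By Lemma \ref{L:5} we have $\lambda\leq4/27$ and $A=A_\pm$. It follows from \eqref{rep} that $\omega\to A_\pm$ uniformly in $\psi$, and hence $S=S_\pm$.

If $\theta$ had no zero at all, the wave would connect two different streams with equal flow force, which is impossible. Two cases remain.

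If $\theta$ has at least two zeros, then by reflection the wave is periodic, with one crest and one trough per minimal period. Let $A$ be the value of $\Theta$ at a crest. Lemma \ref{L:5} gives $f(A)<0$, so $\lambda<4/27$ and $A\in(A_+,A_-)$. By Lemma \ref{L:6}, $\mathcal S$ maps this interval bijectively onto $(S_-,S_+)$. Thus $S=\mathcal S(A)\in(S_-,S_+)$, and $S$ determines $A$. By Proposition \ref{P:1}, it determines the wave.

If $\theta$ has exactly one zero, the wave is solitary, $\lambda\leq4/27$, and $S\in\{S_-,S_+\}$. The zero is not a crest, since this would again give $S\in(S_-,S_+)$. So it is a trough, and the value $A$ of $\Theta$ there satisfies $f(A)>0$. It also exceeds the limit of $\Theta$ at infinity, which is at least $A_+$. Hence $A>A_-$. As $\mathcal S$ is strictly increasing to the right of $A_-$, we get $S=\mathcal S(A)>S_-$. Consequently $\lambda<4/27$, $S=S_+$, and the depth is $d_+$. The equation $\mathcal S(A)=S_+$ determines $A>A_-$, and therefore the wave.

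\emph{Existence.} Let $\lambda<4/27$, and let $J$ be the set of those $A\in(A_+,A_-]$ for which $(\Theta_A,\theta_A,k_A)$ takes values in $Q$. Then $A_-\in J$, and $J$ is relatively closed by \eqref{stab} and \eqref{V}. We show that it is also relatively open.

Let $A\in J$ and $A<A_-$. The solution is a wave with a crest at $\phi=0$, so it is periodic by the first part. Thus $\theta_A$ has a simple zero $\phi_1>0$. For $\tilde A$ close to $A$, the function $\theta_{\tilde A}$ vanishes at $0$ and at a point near $\phi_1$. By reflection, all values of this solution are attained on $[0,\phi_1+1]$. On that interval they are uniformly close to the values of the given wave, which lie in a compact subset of the interior of $Q$. Hence $\tilde A\in J$.

It remains to consider $A=A_-$. Since $2\lambda/d_--d_-^2=d_-(2-3d_-)>0$, there is a $\xi>0$ with
\[
\beta\xi^2=\frac{2\lambda}{d_-}\,\xi\coth\xi-d_-^2 .
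\]
We have $K_1\cos(\xi\,\cdot)=\xi^{-2}(\xi\coth\xi-1)\cos(\xi\,\cdot)$ and $\int_0^1K_\psi\,d\psi=0$. In view of \eqref{lin}, the function $A_--\e\cos(\xi\,\cdot)$ therefore solves \eqref{T} up to an error which is $O(\e^2)$ uniformly on $\R$. It has the same data at $\phi=0$ as $\Theta_{A_--\e}$, so \eqref{con} yields
\[
\|k_{A_--\e}+\e\xi^2\cos(\xi\,\cdot)\|=O(\e^2).
\]
For small $\e>0$, it follows that $\theta_{A_--\e}$ vanishes somewhere in $(\pi/(2\xi),3\pi/(2\xi))$. The solution is then periodic and uniformly within $O(\e)$ of $(A_-,0,0)$. Thus $A_--\e\in J$.

We conclude that $J=(A_+,A_-]$, which provides a wave for every $S\in(S_-,S_+)$. Finally, let $A_n\searrow A_+$, and let $A_n^*\in I$ be the value of $\Theta_{A_n}$ at a trough. As above, $A_n^*>A_-$, and $\mathcal S(A_n^*)=\mathcal S(A_n)\to S_+$. A subsequence converges to some $A^*\in I$ with $\mathcal S(A^*)=S_+$ and $A^*>A_-$. The solution with data $(A^*,0)$ is a pointwise limit of solutions with values in $Q$, so it is a steady wave. It is not a stream, because $f(A^*)>0$, and its flow force is $S_+$. By the first part, it is the solitary wave in $(iii)$.
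\end{proof}

Theorem \ref{T:2} is stated in terms of the head, which for a solitary wave could a priori be much larger than the depth. The speed bound rules this out.

\begin{proof}[Proof of Corollary \ref{C:1}]
By \eqref{FB}, the numbers $B$ and $F$ determine
\[
d=(1+F^2/2)^{-1},\qquad\lambda=d^2(1-d),\qquad\beta=Bd^2 .
\]
If $F\geq\sqrt2$, there is no solitary wave by Theorem \ref{T:1}. Otherwise $d>1/2$, so $\beta\geq3$ and Theorem \ref{T:2} applies. It shows that a solitary wave of depth $d$ exists precisely when $d>2/3$, that is, when $F<1$, and that it is then unique, symmetric, and monotone.

Its trough is the only point where $\theta=0$, so $\min h>F^2d$ by Theorem \ref{T:1}. At the trough we also have $\Theta>A_-$, and \eqref{box} gives $\min h<e^{0.1}d_-$. The ratio $\varrho:=d_-/d<1$ solves $2\varrho^2=F^2(1+\varrho)$. Hence $\varrho<F$ and $\min h<1.11Fd$.
\end{proof}

\end{document}
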